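\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\tOh}{\widetilde{\mathcal{O}}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dbip}{d_{bip}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\tol}{\textsc{Sample-Bip}}
\newcommand{\walk}{\textsc{Walk-Bip}}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{cl}[theo]{Claim}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\title{Near-Optimal Tolerant Bipartiteness Testing in Dense Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ghosh, Mishra, Raychaudhury and Sen [ICALP'22] showed that $\tOh(1/\eps^3)$ adjacency queries distinguish graphs that are $\eps$-close to bipartite from graphs that are $(2+\Omega(1))\eps$-far. For ratios below $2$, the best known bound is $\Oh(1/\eps^4)$, and it comes from recent work on \textsc{MaxCut}. We show that every ratio $1+k$ can be achieved with $\tOh(1/(k^2\eps))$ sampled vertices and $\tOh(1/(k^4\eps^2))$ non-adaptive queries. Both bounds are optimal up to logarithmic factors, and for $k\le 1/5$ even adaptive testers need $\Omega(1/\eps^2)$ queries. The analysis proves a conjecture of Bogdanov and Li. Using it, we also give an adaptive one-sided tester for bipartiteness with $\tOh(1/\eps^{3/2})$ queries. This improves the $\tOh(1/\eps^2)$ bound of Alon and Krivelevich and matches the lower bound of Bogdanov and Trevisan up to logarithmic factors.
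\end{abstract}

\section{Introduction}

A property tester reads a small part of its input and decides whether the input has a property or is far from having it. A \emph{tolerant} tester must also accept inputs that are close to the property. Bipartiteness was among the first graph properties to be tested, by Goldreich, Goldwasser and Ron~\cite{GGR98}, in the model where a query reveals one entry of the adjacency matrix. We determine the exponent of $1/\eps$ in its query complexity, both for ordinary testing and for tolerant testing with a small constant ratio.

We measure distance as Ghosh, Mishra, Raychaudhury and Sen~\cite{GMRS22} do.

\begin{defi}[Bipartite distance]
For a bipartition $f:V(G)\to\{L,R\}$, let $\dbip(G,f)$ be the number of ordered pairs $(u,v)$ with $\{u,v\}\in E(G)$ and $f(u)=f(v)$. Such edges are called \emph{monochromatic}. The \emph{bipartite distance} of $G$ is $\dbip(G):=\min_f\dbip(G,f)$.
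\end{defi}

\begin{theo}[Main result]\label{theo:main}
For all $\eps,k\in(0,1]$, there is a non-adaptive algorithm that, given adjacency queries to an $n$-vertex graph $G$, distinguishes $\dbip(G)\le\eps n^2$ from $\dbip(G)\ge(1+k)\eps n^2$ with probability at least $\frac9{10}$. It samples $\Oh\big(\frac1{k^2\eps}\log\frac2{k\eps}\big)$ vertices, makes $\Oh\big(\frac1{k^4\eps^2}\log^2\frac2{k\eps}\big)$ queries, and runs in time $2^{\Oh(\frac1{k^2\eps}\log\frac2{k\eps})}$.
\end{theo}

The sample and query bounds are close to optimal.

\begin{theo}[Lower bounds]\label{theo:lower}
Let $0<k\le\frac15$, let $\eps$ be at most a small absolute constant, and let $n$ be large in terms of $\eps$ and $k$. Consider an algorithm that solves the problem of Theorem~\ref{theo:main} with probability at least $\frac23$.
\begin{description}
\item[(i)] It examines $\Omega\big(\frac1{k^2\eps}\big)$ vertices. If it is non-adaptive, it makes $\Omega\big(\frac1{k^4\eps^2}\big)$ queries.
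\item[(ii)] Even if it is adaptive, it makes $\Omega\big(\frac1{\eps^2}\big)$ queries.
\end{description}
\end{theo}

With less tolerance, adaptivity gives a polynomial saving.

\begin{theo}[Adaptive tester]\label{theo:adaptive}
For every $\eps\in(0,1]$, there is an algorithm with query and time complexity $\Oh\big(\eps^{-3/2}\log^3\frac2\eps\big)$ that always accepts bipartite graphs, and rejects with probability at least $\frac9{10}$ if $\dbip(G)\ge\eps n^2$. It also accepts with probability at least $\frac9{10}$ if $\dbip(G)\le c\,\eps^{3/2}n^2/\log^3\frac2\eps$, where $c>0$ is an absolute constant.
\end{theo}

\subsection{Our results in the context of literature}

Ghosh et al.~\cite{GMRS22} gave a tolerant tester with ratio $2+k$. They asked about smaller ratios, for which the results of~\cite{AFKK03,MS08} gave $\tOh(k^{-6}\eps^{-6})$ queries. Recently, Bei and Wu~\cite{BW26}, Bender and Krauthgamer~\cite{BK26}, and He~\cite{He26} showed that $\Oh(\gamma^{-2})$ random vertices determine \textsc{MaxCut}, and hence $\dbip$, up to $\pm\gamma n^2$. Taking $\gamma=\Theta(k\eps)$ gives the second row below.

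\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{lcccc}
\hline
 & Ratio & Vertices & Queries & Time\\ \hline
\cite{GMRS22} & $2+k$ & $\tOh(k^{-5}\eps^{-2})$ & $\tOh(k^{-8}\eps^{-3})$ & $2^{\tOh(k^{-3}\eps^{-1})}$\\
\cite{BW26,BK26,He26} & $1+k$ & $\Oh(k^{-2}\eps^{-2})$ & $\Oh(k^{-4}\eps^{-4})$ & $2^{\Oh(k^{-2}\eps^{-2})}$\\
Theorem~\ref{theo:main} & $1+k$ & $\tOh(k^{-2}\eps^{-1})$ & $\tOh(k^{-4}\eps^{-2})$ & $2^{\tOh(k^{-2}\eps^{-1})}$\\ \hline
\end{tabular}
\end{center}

The second row has no logarithmic factors, so it remains slightly better when $\eps$ is constant and $k\to0$. The error bounds of~\cite{BW26,BK26} also improve with the edge density, which handles graphs with $\Oh(\eps n^2)$ edges. Our error bound scales with the bipartite distance itself, whatever the density. Theorem~\ref{theo:lower}(i) extends the lower bounds of~\cite{BW26,He26} from constant $\eps$ to all $\eps$, by the argument of~\cite{BW26}. He~\cite{He26} also proved an adaptive $\Omega(\gamma^{-3})$ bound for additive estimation, which is incomparable with Theorem~\ref{theo:lower}(ii).

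For non-tolerant testing, Alon and Krivelevich~\cite{AK02} improved the $\tOh(\eps^{-3})$ queries of~\cite{GGR98} to $\tOh(\eps^{-2})$, and Xu~\cite{Xu26} recently obtained $\Oh(\eps^{-2})$. Bogdanov and Trevisan~\cite{BT04} proved lower bounds of $\Omega(\eps^{-2})$ for non-adaptive testers and $\Omega(\eps^{-3/2})$ for adaptive ones. Gonen and Ron~\cite{GoR07} achieved $\tOh(\eps^{-3/2})$ for graphs of maximum degree $\Oh(\eps n)$.

Bogdanov and Li~\cite{BL10} conjectured that $\tOh(1/\eps)$ random vertices of an $\eps$-far graph induce an $\widetilde\Omega(\eps)$-far graph. They proved this for almost regular graphs, and showed that the conjecture implies a tester with some exponent below $2$. To our knowledge, no exponent below $2$ was known unconditionally for general graphs. Corollary~\ref{coro:sample} proves the conjecture, and Theorem~\ref{theo:adaptive} reaches the optimal exponent $3/2$. With Theorem~\ref{theo:lower}(ii), this shows that tolerant bipartiteness testing is polynomially harder than the non-tolerant problem.

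\subsection{Other related works}

Goldreich and Ron~\cite{GR99} introduced random walks for testing bipartiteness of bounded-degree graphs, and Fei and Rubinfeld~\cite{FR26} recently showed that walks of logarithmic length suffice there. Yoshida~\cite{Y26} studies tolerant bipartiteness testing with adjacency lists. In the dense model, Seth~\cite{S25} gave a tolerant tester for large independent sets, with a polylogarithmic ratio and nearly optimal sample size.

\subsection{Organization}

Section~\ref{sec:overview} outlines the proofs. Section~\ref{sec:algo} describes the tolerant tester and Section~\ref{sec:correct} proves it correct. Sections~\ref{sec:adaptive} and~\ref{sec:lower} prove Theorems~\ref{theo:adaptive} and~\ref{theo:lower}. Section~\ref{sec:conclusion} lists open questions. Two standard lemmas are proved in Appendix~\ref{sec:app}.

\subsection{Notations}

All graphs are simple, and $G[S]$ is the subgraph induced by $S$. We write $b(G):=\dbip(G)/2$ for the least number of monochromatic edges, and $\delta:=\dbip(G)/n^2$ for the normalized distance of the input. A \emph{$p$-sample} contains each vertex independently with probability $p$. The symbols $\sigma_v$ and $\sigma_{v,i}$ denote independent uniform signs. For a vector $\xi$, we put $\xi(A):=\sum_{u\in A}\xi_u$. The base of $\log$ is $2$.

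The \emph{$\ell$-fold blow-up} of $G$ replaces each vertex by $\ell$ non-adjacent copies. This multiplies $b(G)$ by exactly $\ell^2$. For one inequality, copy an optimal bipartition; for the other, keep one random copy of each vertex. A query to the blow-up costs one query to $G$, so our algorithms may assume that $n$ is as large as needed.

\section{Overview of the proofs}\label{sec:overview}

\subsection{Brief description of the algorithm}

The tolerant tester samples about $q=\tOh(1/(k^2\eps))$ vertices, computes the bipartite distance of the induced subgraph, and compares it with $(1+\frac k2)\eps q^2$.

\subsection{Completeness}

An optimal bipartition of $G$ restricts to a good bipartition of the sample. A variance computation is enough to show this.

\subsection{Soundness}

We must show that the sample has no unusually good bipartition of its own. As in~\cite{BW26}, we halve the vertex set repeatedly. To analyze one halving, we turn an optimal bipartition of the random half into a bipartition of the whole graph, placing one vertex at a time greedily, in the spirit of~\cite{GGR98,MS08}. Each placed vertex receives weight $1-\eta$ instead of $1$. The total loss is then at most $\sum_v(\sigma_v-\eta)\min\{\ell_v,r_v\}$, where $\ell_v$ and $r_v$ are the weights of the neighbors of $v$ on the two sides.

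The supremum of such a sum is an offset Rademacher complexity~\cite{LRS15}. Applying contraction directly, as the additive analyses~\cite{BW26,BK26} do, separates $\ell_v$ from $r_v$. That is too costly here, because one of them may be much larger than their minimum. We instead cut the minimum into dyadic slices, and compare each slice with hitting probabilities that are small whenever \emph{either} side is small.

\subsection{The adaptive tester}

After sampling, we have an $N$-vertex graph, $N=\tOh(1/\eps)$, with bipartite distance $\Omega(N\log N)$. We search it for an odd closed walk, as in~\cite{GR99,GoR07,BL10}. Our walk queries its current vertex against a random vertex and moves if it finds an edge.

The main observation is that a simple graph has few edges inside a small set, so a cut with many edges must contain many edges that are long in any vertex ordering. This strengthens the usual Cheeger-type estimate. It shows that, on a suitable vertex set, even and odd visits balance out quickly enough for two walks to meet with opposite parities. The meeting probability is bounded by the standard second moment method for intersections of Markov chains (see~\cite{LPS03}). A capacity argument over $\Oh(\log N)$ walk lengths then shows that good meeting points are easy to reach.

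\section{Algorithm for Tolerant Bipartite Testing (Proof of Theorem~\ref{theo:main})}\label{sec:algo}

\subsection*{Formal description of algorithm $\tol(G,\eps,k)$}

\begin{description}
\item[Step-1] Let $q_0:=\frac{C_0}{k^2\eps}\log\frac2{k\eps}$ for a large absolute constant $C_0$, and assume $n\ge q_0$. Choose $p\in\{1,\frac12,\frac14,\dots\}$ so that $q:=pn\in[q_0,2q_0)$. Draw a $p$-sample $S$. If $|S|\notin[q/2,2q]$, \textsc{Accept} and stop.
\item[Step-2] Query all pairs in $S$, and compute $\dbip(G[S])$ by exhaustive search.
\item[Step-3] \textsc{Accept} if $\dbip(G[S])\le(1+\frac k2)\eps q^2$, and \textsc{Reject} otherwise.
\end{description}

The algorithm examines at most $2q$ vertices, makes at most $2q^2$ queries, and takes time $2^{\Oh(q)}$. These are the bounds in Theorem~\ref{theo:main}. By Chebyshev's inequality, it stops in Step-1 with probability at most $4/q\le0.01$. It remains to prove completeness and soundness.

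\section{Proof of Correctness of \tol}\label{sec:correct}

Fix an optimal bipartition $f$ of $G$, and let $Y:=\dbip(G[S],f)/q^2$. There are $\delta n^2/2$ monochromatic edges, and each shares a vertex with at most $2n$ others. Hence
\begin{equation}\label{eq:var}
\E Y=\delta,\qquad \operatorname{Var}Y\le\frac4{q^4}\cdot\frac{\delta n^2}2\,(p^2+2np^3)\le\frac{6\delta}q .
\end{equation}

\subsection{Proof of Completeness}

\begin{theo}
If $\delta\le\eps$, then \tol\ accepts with probability at least $\frac9{10}$.
\end{theo}

\begin{proof}
Rejection implies $Y>(1+\frac k2)\eps$. By~\eqref{eq:var}, this has probability at most $24/(k^2\eps q)\le\frac1{10}$.
\end{proof}

\subsection{Proof of Soundness}

\begin{theo}\label{theo:sound}
If $\delta\ge(1+k)\eps$, then \tol\ rejects with probability at least $\frac9{10}$.
\end{theo}

The proof rests on the next lemma, which we prove afterwards.

\begin{lem}[Sampling lemma]\label{lem:sampling}
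Let $S$ be a $p$-sample of $G$, where $p\in\{1,\frac12,\frac14,\dots\}$ and $q=pn\ge2$. Then
\[
0\le\delta-\frac{\E\,\dbip(G[S])}{q^2}\le\Oh\Bigg(\sqrt{\frac{\delta\log q}q}+\frac{\log q}q\Bigg).
\]
\end{lem}

\begin{coro}\label{coro:sample}
If $\delta\ge\eps$, then the sample of Step-1 satisfies $\dbip(G[S])\ge(1-\frac k5)\delta q^2$ with probability at least $0.99$.
\end{coro}

\begin{proof}
The random variable $Y-\dbip(G[S])/q^2$ is nonnegative. For large $C_0$, the ratio $(\log q)/q$ is at most an arbitrarily small constant times $k^2\delta$. So Lemma~\ref{lem:sampling} bounds the mean of this variable by $k\delta/2000$, and it exceeds $k\delta/10$ with probability at most $0.005$. By~\eqref{eq:var}, $Y<(1-\frac k{10})\delta$ with probability at most $600/(k^2\delta q)\le0.005$.
\end{proof}

Since $(1-\frac k5)(1+k)>1+\frac k2$, Theorem~\ref{theo:sound} follows. Taking $k=1$ gives the conjecture of Bogdanov and Li. The same conclusion holds for a uniform sample of fixed size $\lceil 2q\rceil$, with an $\Omega(\eps)$ distance, because adding vertices cannot decrease $\dbip$.

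\subsection*{Proof of Sampling lemma (Lemma~\ref{lem:sampling})}

We apply the following lemma once for each halving of the sample.

\begin{lem}[Halving lemma]\label{lem:halving}
Let $H$ have $N\ge1$ vertices, and let $S$ be a $\frac12$-sample of $H$. For every $\eta\in(0,1]$,
\[
b(H)-4\,\E\, b(H[S])\le2\eta\, b(H)+\Oh\big(N\log(2N)/\eta\big).
\]
\end{lem}

Let $S_0=V(G)$, and let $S_{i+1}$ be a $\frac12$-sample of $S_i$. Put $n_i:=n/2^i$ and $\delta_i:=\E\,\dbip(G[S_i])/n_i^2$. Then $\delta_0=\delta$, and restricting $f$ shows that $\delta_i\le\delta$. Conditioned on containing a given vertex, $S_i$ has expected size at most $1+n_i$. So Jensen's inequality gives $\E\big[|S_i|\log(2|S_i|)\big]\le n_i\log(2+2n_i)$.

Apply Lemma~\ref{lem:halving} to $G[S_i]$, take expectations, and multiply by $2/n_i^2$. For $n_i\ge2$ we get
\[
\delta_i-\delta_{i+1}\le2\eta\delta+\Oh\Big(\frac{\log n_i}{\eta\, n_i}\Big).
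\]
With $\eta=\min\{1,\sqrt{\log n_i/(\delta n_i)}\}$, the right side is $\Oh\big(\sqrt{\delta\log n_i/n_i}+\log n_i/n_i\big)$. Summing over $n_i=2q,4q,\dots,n$ proves the lemma, because the terms decay geometrically. \qed

\subsection*{Proof of Halving lemma (Lemma~\ref{lem:halving})}

We use the following inequality.

\begin{lem}[Offset lemma]\label{lem:offset}
Let $1\le M\le d$, and fix sets $A_v,B_v\subseteq[d]$ for $v\in[M]$. For every $\eta\in(0,1]$,
\[
\E\sup_{\xi\in[0,1]^d}\sum_{v=1}^M(\sigma_v-\eta)\min\{\xi(A_v),\xi(B_v)\}=\Oh\big(d\log(2d)/\eta\big).
\]
\end{lem}

Let $V(H)=[N]$ and $S=\{v:\sigma_v=-1\}$. A \emph{configuration} gives each vertex $v$ a side and a weight $w_v\ge0$. Its cost is the sum of $w_uw_v$ over monochromatic edges. Start with $w_v=1-\sigma_v$, with optimal sides on $S$ and arbitrary sides elsewhere. The cost is $4b(H[S])$.

Process $v=1,\dots,N$ in order. Let $\ell_v$ and $r_v$ be the total current weights of the neighbors of $v$ in $L$ and in $R$. At this moment, the edges at $v$ cost at least $(1-\sigma_v)\min\{\ell_v,r_v\}$. Give $v$ weight $1-\eta$ and put it on the cheaper side. Its edges now cost $(1-\eta)\min\{\ell_v,r_v\}$. At the end all weights equal $1-\eta$, so
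\begin{equation}\label{eq:hybrid}
(1-\eta)^2b(H)\le4b(H[S])+\sum_v(\sigma_v-\eta)\min\{\ell_v,r_v\}.
\end{equation}

Encode the process by a vector $\xi\in[0,1]^{4N}$ indexed by $[N]\times\{L,R\}\times\{\mathrm{old},\mathrm{new}\}$. The entry $(u,c,\mathrm{old})$ is half the initial weight of $u$ if its initial side is $c$, and is $0$ otherwise. The entry $(u,c,\mathrm{new})$ is defined likewise from the final configuration. Put
\[
A_v:=\{(u,L,\mathrm{new}):\{u,v\}\in E(H),\,u<v\}\cup\{(u,L,\mathrm{old}):\{u,v\}\in E(H),\,u>v\},
\]
and define $B_v$ with $R$ in place of $L$. Then $\ell_v=2\xi(A_v)$ and $r_v=2\xi(B_v)$. Although $\xi$ depends on the signs, the sets $A_v$ and $B_v$ do not. Take expectations in~\eqref{eq:hybrid}, apply Lemma~\ref{lem:offset}, and use $(1-\eta)^2\ge1-2\eta$. \qed

\subsection*{Proof of Offset lemma (Lemma~\ref{lem:offset})}

Write $\phi_v:=\min\{\xi(A_v),\xi(B_v)\}\in[0,d]$. Let $t$ range over the scales $d/2^j$ for $0\le j\le\lceil\log d\rceil$, and let $s:=d/t$, which is an integer. Let $\psi_{t,v}$ be the length of $[0,\phi_v]\cap[t/2,t]$. Then
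\begin{equation}\label{eq:slices}
0\le\phi_v-\sum_t\psi_{t,v}\le\tfrac12 .
\end{equation}
Define the increasing function $\rho_t(a):=1-(1-a/d)^s$ on $[0,d]$. With $\alpha:=\rho_t(\xi(A_v))$ and $\beta:=\rho_t(\xi(B_v))$, put
\[
F_{t,v,1}:=\alpha^2\beta^2,\qquad F_{t,v,2}:=\alpha^3\beta^2,\qquad F_{t,v,3}:=\alpha^2\beta^3 .
\]
All of these are functions of $\xi$.

\begin{cl}\label{cl:features}
Let $\Lambda:=450$.
\begin{description}
\item[(i)] $\sum_t\sum_{i=1}^3 tF_{t,v,i}\le12\phi_v$.
\item[(ii)] $|\psi_{t,v}(\xi)-\psi_{t,v}(\xi')|\le\Lambda t\max_i|F_{t,v,i}(\xi)-F_{t,v,i}(\xi')|$ for all $\xi,\xi'$.
\item[(iii)] $\E\sup_\xi\sum_v(\Lambda\sigma_v-\frac\eta{12})F_{t,v,i}\le30\Lambda^2s/\eta$ for all $t$ and $i$.
\end{description}
\end{cl}

\begin{proof}
(i) Since $\rho_t(a)\le\min\{1,a/t\}$, each $F_{t,v,i}$ is at most $\min\{1,\phi_v/t\}^2$. Over dyadic scales, $\sum_{t\le\phi_v}t+\sum_{t>\phi_v}\phi_v^2/t\le4\phi_v$.

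(ii) Drop the indices $t,v$, and mark values at $\xi'$ with a prime. We may assume $\psi>\psi'$, so that $\phi>\max\{\phi',t/2\}$. Put $\mu:=\rho_t(\phi)=\min\{\alpha,\beta\}$. On $[t/2,t]$, the derivative of $\rho_t$ is at least $1/(et)$. Hence $\psi-\psi'\le et(\mu-\mu')$. Also $\mu\ge1-e^{-1/2}>\frac13$, so $F_1\ge\frac1{81}$. Since $F_1\mu=\min\{F_2,F_3\}$ and $\mu'\le1$,
\[
F_1(\mu-\mu')=(F_1\mu-F_1'\mu')+\mu'(F_1'-F_1)\le2\max_i|F_i-F_i'|.
\]
The claim follows because $162e<450$.

(iii) We use random sparsification, in the manner of Maurey's empirical method. Draw five groups of $s$ independent uniform indices from $[d]$. Keep each drawn index $u$ independently with probability $\xi_u$. A group \emph{hits} a set if it has a kept index in that set. It hits $A_v$ with probability $\alpha$, and $B_v$ with probability $\beta$. Therefore $F_{t,v,i}=\E I_v$, where $I_v$ indicates that prescribed groups hit $A_v$ and other prescribed groups hit $B_v$.

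The law of the drawn indices does not depend on $\xi$. Once they are fixed, the vector $(I_v)_v$ has at most $2^{5s}$ possible values. So it suffices to bound the expected maximum of $Z_I:=\sum_v(\Lambda\sigma_v-\frac\eta{12})I_v$ over $2^{5s}$ fixed vectors $I\in\{0,1\}^M$. For $\tau:=\eta/(6\Lambda^2)$,
\[
\E\,e^{\tau(\Lambda\sigma_v-\eta/12)}\le e^{\tau^2\Lambda^2/2-\tau\eta/12}=1 .
\]
Thus $\E\max_IZ_I\le\tau^{-1}\ln\sum_I\E\,e^{\tau Z_I}\le5s/\tau$.
\end{proof}

By~\eqref{eq:slices} and part (i),
\[
\sum_v(\sigma_v-\eta)\phi_v\le\frac d2+\sum_t\sum_v\Big(\sigma_v\psi_{t,v}-\frac{\eta t}{12}\sum_iF_{t,v,i}\Big).
\]
Fix a scale $t$. By part (ii) and the contraction inequality (Lemma~\ref{lem:contraction}), replacing $\sigma_v\psi_{t,v}$ by $\Lambda t\sum_i\sigma_{v,i}F_{t,v,i}$ does not decrease the expected supremum of its term. By part (iii), that expected supremum is then at most $3t\cdot30\Lambda^2s/\eta=\Oh(d/\eta)$. There are $\Oh(\log(2d))$ scales. This proves Lemma~\ref{lem:offset} and completes the proof of Theorem~\ref{theo:main}. \qed

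\section{Algorithm for Adaptive Bipartite Testing (Proof of Theorem~\ref{theo:adaptive})}\label{sec:adaptive}

\begin{defi}[$\lambda$-walk]
Let $H$ have $N$ vertices and let $\lambda>0$. At each step, a \emph{$\lambda$-walk} at $v$ stops with probability $\lambda/(N+\lambda)$. Otherwise it picks a uniform $u\in V(H)$ and queries $\{u,v\}$. It moves to $u$ if this pair is an edge, and stays at $v$ if not. Its \emph{parity} is the parity of the number of moves made so far. The walk is \emph{odd} if it visits some vertex with both parities.
\end{defi}

A $\lambda$-walk makes $N/\lambda$ queries in expectation. An odd walk certifies that $H$ is not bipartite.

\subsection*{Formal description of algorithm $\walk(G,\eps)$}

\begin{description}
\item[Step-1] Run Step-1 of $\tol(G,\eps,1)$. Put $H:=G[S]$, $N:=|S|$, and
\[
\kappa:=\frac1{1000}\sqrt{\frac N{1+\ln N}},\qquad J:=\lceil\log(4N)\rceil,\qquad\lambda_j:=\frac{2^j\kappa}N,\qquad Q:=\frac{2^{15}(J+1)N^2}\kappa .
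\]
\item[Step-2] For each $j=0,\dots,J$, run $2^{j+15}$ independent $\lambda_j$-walks in $H$, each from a uniform vertex. If the number of queries reaches $100Q$, \textsc{Accept} and stop.
\item[Step-3] \textsc{Reject} if some walk is odd, and \textsc{Accept} otherwise.
\end{description}

Without the cutoff, the expected number of queries is $Q$. Since $N=\Oh(\frac1\eps\log\frac2\eps)$, we have $Q=\Oh(N^{3/2}\log^{3/2}N)=\Oh(\eps^{-3/2}\log^3\frac2\eps)$. There are $\Oh(N)$ walks, and a time-stamped table of parities detects odd walks in constant time per step.

\subsection{Proof of Completeness}

Bipartite graphs are never rejected. In general, rejection requires querying an edge that is monochromatic under a fixed optimal bipartition $f$ of $G$. The uniform distribution is stationary for the walk, and stopping is independent of position. So, given $S$, each query is a uniform pair in $S\times S$, and the rejection probability is at most $Q\,\dbip(H,f)/N^2$. Since $N\ge q/2$, averaging over $S$ with~\eqref{eq:var} gives $\Oh(\delta\,\eps^{-3/2}\log^3\frac2\eps)$. This proves the tolerance claim.

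\subsection{Proof of Soundness}

\begin{lem}[Odd walk lemma]\label{lem:odd}
If $b(H)\ge3(J+1)N$, then for some $j\in\{0,\dots,J\}$, a $\lambda_j$-walk from a uniform vertex is odd with probability at least $2^{-j-13}$.
\end{lem}

Suppose $\delta\ge\eps$. By Corollary~\ref{coro:sample}, with probability at least $0.98$ we have both $N\in[q/2,2q]$ and $b(H)\ge\frac25\eps q^2$. For large $C_0$, the latter is at least $3(J+1)N$. By Lemma~\ref{lem:odd}, some walk is then odd with probability at least $1-e^{-4}$. The cutoff is reached with probability at most $0.01$. So Theorem~\ref{theo:adaptive} follows from the lemma.

\subsection*{Proof of Odd walk lemma (Lemma~\ref{lem:odd})}

Let $A$ and $D$ be the adjacency and degree matrices of $H$, and put
\[
\Gamma:=(D-A+\lambda I)^{-1},\qquad\Gamma^-:=(D+A+\lambda I)^{-1}.
\]
The walk has the symmetric substochastic transition matrix $P=(NI-D+A)/(N+\lambda)$, and $\sum_{t\ge0}P^t=(N+\lambda)\Gamma$. Giving each move the sign $-1$ replaces $A$ by $-A$. Hence a walk from $z$ makes $(N+\lambda)\Gamma(z,y)$ visits to $y$ in expectation, and the expected number of even visits minus odd visits is $(N+\lambda)\Gamma^-(z,y)$.

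For $\pi:V(H)\to\mathbb R$, define the energy
\[
\cE_\lambda(\pi):=\pi^{\top}\Gamma^{-1}\pi=\sum_{\{u,v\}\in E(H)}(\pi(u)-\pi(v))^2+\lambda\sum_v\pi(v)^2 .
\]
The \emph{capacity} $\capa_\lambda(W)$ is the minimum of $\cE_\lambda(\pi)$ subject to $\pi=1$ on $W$. We call the minimizer the \emph{potential} of $W$. By truncation, it takes values in $[0,1]$. Hence $\nu:=\Gamma^{-1}\pi$ is nonnegative on $W$. By minimality $\nu$ vanishes outside $W$, and so $\nu(W)=\capa_\lambda(W)$.

\begin{defi}[Good vertex]
A vertex $z$ is \emph{$\lambda$-good} if, with probability at least $\frac1{64}$, two independent $\lambda$-walks from $z$ visit a common vertex with opposite parities. The set of $\lambda$-good vertices is denoted by $W_\lambda$.
\end{defi}

We use three claims, which are proved below.

\begin{cl}\label{cl:hit}
A $\lambda$-walk from a uniform vertex is odd with probability at least $\capa_\lambda(W_\lambda)/(2^{13}\lambda N)$.
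\end{cl}

\begin{cl}\label{cl:level}
Let $g$ be a real function on the vertices of a simple graph. Let $\alpha<\beta$ and $B>0$, and let $\bar g$ be $g$ truncated to $[\alpha,\beta]$. Suppose that at most $M$ vertices have values in $(\alpha,\beta)$, and that for every $r\in(\alpha,\beta)$ at least $B$ edges leave the set $\{g>r\}$. Then
\[
\sum_{\text{edges }\{u,v\}}(\bar g(u)-\bar g(v))^2\ge\frac{B(\beta-\alpha)^2}{8(1+M/\sqrt B)} .
\]
\end{cl}

\begin{cl}\label{cl:good}
Let $X\subseteq V(H)$ satisfy $b(H[X])\ge2N$. If some function $\pi$ has $\pi\ge1$ on $X$ and $\cE_\lambda(\pi)\le8\kappa$, then $X$ contains a $\lambda$-good vertex.
\end{cl}

By Claim~\ref{cl:hit}, it suffices to show that $\capa_{\lambda_j}(W_{\lambda_j})>\kappa$ for some $j$. Suppose not, and let $\pi_j$ be the potential of $W_{\lambda_j}$ for the parameter $\lambda_j$.

If at least $N$ edges left $\{\pi_j>r\}$ for every $r\in(\frac12,1)$, then Claim~\ref{cl:level} with $B=M=N$ would give $\cE_{\lambda_j}(\pi_j)\ge\sqrt N/64>\kappa$. So there is $r_j\in(\frac12,1)$ such that fewer than $N$ edges leave $R_j:=\{\pi_j>r_j\}$. Note that $R_j\supseteq W_{\lambda_j}$. Also $R_J=\emptyset$, since a vertex of $R_J$ would alone contribute more than $\lambda_J/4\ge\kappa$ to the energy.

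Put $R_{-1}:=V(H)$. The sets
\[
X_j:=R_{j-1}\setminus(R_j\cup\dots\cup R_J),\qquad j=0,\dots,J,
\]
partition $V(H)$. Every edge between two parts leaves one of $R_0,\dots,R_{J-1}$. Hence $\sum_jb(H[X_j])\ge b(H)-JN$, and some part has $b(H[X_j])\ge2N$.

If $j=0$, take $\pi\equiv1$, which has $\cE_{\lambda_0}(\pi)=\kappa$. If $j\ge1$, take $\pi=2\pi_{j-1}$. This is at least $1$ on $X_j$, and $\cE_{\lambda_j}(\pi)\le8\cE_{\lambda_{j-1}}(\pi_{j-1})\le8\kappa$. By Claim~\ref{cl:good}, $X_j$ meets $W_{\lambda_j}$. But $X_j$ is disjoint from $R_j$, a contradiction. This proves the lemma, subject to the three claims.

\begin{proof}[{\bf Proof of Claim~\ref{cl:hit}}]
Let $x_0,\dots,x_T$ be the walk. Let $O_t$ be the event that there are times $t_1\le t\le t_2\le T$ with $x_{t_1}=x_{t_2}$ and an odd number of moves between them.

The walk begins with a given sequence $v_0,\dots,v_t$ with probability $\frac1N\prod_iP(v_i,v_{i+1})$. By symmetry of $P$, this is $\frac{N+\lambda}{\lambda N}$ times the probability that a walk from $v_t$ is exactly $v_t,\dots,v_0$ and then stops. The continuation after time $t$ is an independent walk from $v_t$. Therefore, for $z\in W_\lambda$,
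\[
\sum_t\pr(t\le T,\ x_t=z)=\frac{N+\lambda}{\lambda N},\qquad\sum_t\pr(O_t,\ x_t=z)\ge\frac1{64}\cdot\frac{N+\lambda}{\lambda N}.
\]
We may assume $W_\lambda\ne\emptyset$. Let $\pi$ be its potential, $\nu=\Gamma^{-1}\pi$, and $K=\capa_\lambda(W_\lambda)$. Put $Z:=\frac1{N+\lambda}\sum_{t\le T}\nu(x_t)\mathbf 1_{O_t}$. Then $\E Z\ge K/(64\lambda N)$. Dropping the indicators and ordering the two times gives
\[
\E Z^2\le\frac2{\lambda N}\,\nu^\top\Gamma\nu=\frac{2K}{\lambda N}.
\]
If $Z>0$, the walk is odd. The claim follows from $\pr(Z>0)\ge(\E Z)^2/\E Z^2$.
\end{proof}

\begin{proof}[{\bf Proof of Claim~\ref{cl:level}}]
Sort the values in $(\alpha,\beta)$, with multiplicity, and cut $[\alpha,\beta]$ at every $(\lfloor\sqrt B\rfloor+1)$-th value. This gives at most $1+M/\sqrt B$ intervals, each with at most $\sqrt B$ vertices in its interior.

Consider one interval $I$. At least $B$ edges cross its midpoint. Because the graph is simple, at most $B/2$ of them have both ends in the interior of $I$. Each of the others spans at least half of $I$. The squared length of an edge is at least the sum of its squared overlaps with the intervals. So the sum in the claim is at least $\frac B8\sum_I|I|^2$, and the Cauchy--Schwarz inequality finishes the proof.
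\end{proof}

\begin{proof}[{\bf Proof of Claim~\ref{cl:good}}]
Choose a nonempty $U\subseteq X$ maximizing $b(H[U])/\sqrt{|U|}$. The maximum is at least $2\sqrt N$, so
\[
h:=\frac{b(H[U])}{2|U|}\ge\sqrt{\frac N{|U|}}\ge1 .
\]
For $T\subseteq U$, maximality gives $b(H[U\setminus T])\le b(H[U])\sqrt{1-|T|/|U|}\le b(H[U])-h|T|$. Any bipartition of $T$ can be combined with an optimal bipartition of $U\setminus T$. Hence every bipartition of $T$ satisfies
\begin{equation}\label{eq:expand}
\#\{\text{monochromatic edges inside }T\}+\#\{\text{edges between $T$ and $U\setminus T$}\}\ge h|T|.
\end{equation}
This is a variant of the bipartiteness ratio of Trevisan~\cite{T12}.

\medskip\noindent\emph{The parities nearly cancel.} We show that every $z\in U$ satisfies
\begin{equation}\label{eq:signed}
\sum_{y\in U}\Gamma^-(z,y)^2\le\frac{6400(1+\ln N)}{h^2}.
\end{equation}
Put $g:=\Gamma^-(z,\cdot)$, and let $g_1\ge g_2\ge\cdots$ be the values of $|g|$ on $U$. Choose $i$ maximizing $ig_i^2$, and put $\theta:=g_i$, which is positive since $g(z)>0$. It suffices to prove $\theta\sqrt i\le80/h$, because then $g_m^2\le6400/(h^2m)$ for every $m$.

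Let $\widehat H$ be the double cover of $H$. Its vertices are the pairs $(v,s)$ with $s=\pm1$, and $(u,s)$ is adjacent to $(v,-s)$ whenever $\{u,v\}\in E(H)$. It is a simple graph. Put $\widehat g(v,s):=s\,g(v)$. If $\widehat\Delta$ is the Laplacian of $\widehat H$, then
\[
(\widehat\Delta+\lambda I)\widehat g=\mathbf 1_{(z,1)}-\mathbf 1_{(z,-1)}.
\]
Take the inner product with $\psi:=\min\{\max\{\widehat g-\theta/2,0\},\theta/2\}$. Since $\psi$ is a nondecreasing $1$-Lipschitz function of $\widehat g$, and $\psi\widehat g\ge0$, we obtain
\[
\sum_{\{x,x'\}\in E(\widehat H)}(\psi(x)-\psi(x'))^2\le\psi(z,1)-\psi(z,-1)\le\frac\theta2 .
\]

Now restrict $\widehat H$ to $U\times\{\pm1\}$. For $r\in(\theta/2,\theta)$, apply~\eqref{eq:expand} to $T=\{y\in U:|g(y)|>r\}$, bipartitioned by the sign of $g$. Each edge counted there has a lift that leaves $\{\widehat g>r\}$. So at least $h|T|\ge hi$ edges leave this set. By the choice of $i$, at most $4i$ vertices of the restriction have $\widehat g>\theta/2$. Claim~\ref{cl:level} now gives
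\[
\frac\theta2\ge\frac{hi\,\theta^2}{32(1+4\sqrt{i/h})}\ge\frac{h\sqrt i\,\theta^2}{160}.
\]
This proves~\eqref{eq:signed}.

\medskip\noindent\emph{Some vertex has a large overlap.} Choose $z\in U$ maximizing $\sum_{y\in U}\Gamma(z,y)^2$, and call the maximum $a$. By the Cauchy--Schwarz inequality,
\[
|U|^2\le(\mathbf 1_U^\top\pi)^2\le(\mathbf 1_U^\top\Gamma\mathbf 1_U)\,\cE_\lambda(\pi).
\]
So the average entry of $\Gamma$ on $U\times U$ is at least $1/(8\kappa)$, and $a\ge|U|/(64\kappa^2)$. Since $h^2\ge N/|U|$, our choice of $\kappa$ makes the right side of~\eqref{eq:signed} at most $a/2$.

\medskip\noindent\emph{This vertex is good.} Run two independent $\lambda$-walks from $z$. Let $\ell_0(y)$ and $\ell_1(y)$ be the numbers of even and odd visits of the first walk to $y$, divided by $N+\lambda$, and let $\ell=\ell_0+\ell_1$. Define $\ell_0',\ell_1',\ell'$ in the same way for the second walk. For $Z:=\sum_{y\in U}\big(\ell_0(y)\ell_1'(y)+\ell_1(y)\ell_0'(y)\big)$, we have
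\[
\E Z=\frac12\sum_{y\in U}\big(\Gamma(z,y)^2-\Gamma^-(z,y)^2\big)\ge\frac a4 .
\]
By the Markov property, $\E[\ell(y)\ell(y')]\le(\Gamma(z,y)+\Gamma(z,y'))\,\Gamma(y,y')$. Since $Z\le\sum_{y\in U}\ell(y)\ell'(y)$,
\[
\E Z^2\le\sum_{y,y'\in U}\big(\E[\ell(y)\ell(y')]\big)^2\le4\sum_{y\in U}\Gamma(z,y)^2\sum_{y'\in U}\Gamma(y,y')^2\le4a^2 ,
\]
where the last step uses the maximality of $z$. Hence $\pr(Z>0)\ge\frac1{64}$, and $z$ is $\lambda$-good.
\end{proof}

\section{Lower Bounds (Proof of Theorem~\ref{theo:lower})}\label{sec:lower}

In both parts we give two input distributions that a deterministic algorithm cannot distinguish.

\subsection{Non-adaptive queries and examined vertices}

We follow the computation of Bei and Wu~\cite{BW26} (see also~\cite{He26}) at a lower edge density. Let $p:=2(1+2k)\eps\le\frac12$ and $\theta:=3k$. The far distribution is $G(n,p)$. For the close distribution, draw independent uniform signs $z_v$, and include each edge $\{u,v\}$ independently with probability $p(1-\theta z_uz_v)$.

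As $n\to\infty$, Chernoff bounds and a union bound over bipartitions show the following with probability $1-o(1)$. The first graph has $\delta\ge(1+2k)\eps-o(1)$, which exceeds $(1+k)\eps$. The second has $\delta\le(1-3k)(1+2k)\eps+o(1)$, which is below $\eps$.

Fix a set $F$ of $Q$ queried pairs, and put $\rho:=p\theta^2/(1-p)=\Oh(k^2\eps)$. The $\chi^2$-divergence of the close answer distribution from the far one satisfies
\[
1+\chi^2=\E_{z,z'}\prod_{\{u,v\}\in F}(1+\rho z_uz_vz_u'z_v')=\sum_{\substack{F'\subseteq F\\ \text{all degrees even}}}\rho^{|F'|}\le\prod_{\text{cycles }C\subseteq F}\big(1+\rho^{|C|}\big).
\]
The inequality holds because every such $F'$ is an edge-disjoint union of cycles. If $A_F$ is the adjacency matrix of $F$, then the number of $\ell$-cycles is at most $\operatorname{tr}A_F^\ell\le(2Q)^{\ell/2}$. So if $\rho\sqrt{2Q}\le\frac14$, then $\chi^2\le e^{1/48}-1$, and the total variation distance is below $\frac1{10}$. Hence $Q=\Omega(k^{-4}\eps^{-2})$.

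Both distributions are invariant under relabeling. An algorithm that examines $s$ vertices can therefore be simulated by reading all pairs among $s$ fixed vertices. This gives $s=\Omega(k^{-2}\eps^{-1})$ and proves part (i).

\subsection{Adaptive queries}

We use sparse linear systems that are locally independent, as Bogdanov, Obata and Trevisan~\cite{BOT02} did for bounded-degree graphs, together with a standard Hadamard-type parity gadget. The additional step is to hide each right-hand side so that reading it costs $\Omega(1/\eps)$ queries.

Let $N:=\lfloor1/(3000\eps)\rfloor$ and $m:=200N$. By Lemma~\ref{lem:triples}, there are triples $T_1,\dots,T_m\subseteq[N]$ such that any $\gamma N$ or fewer are linearly independent over $\mathbb F_2$, where $\gamma>0$ is an absolute constant. Given $c\in\{\pm1\}^m$ and independent uniform indices $i_1,\dots,i_m\in[N]$, build a graph $B$ on $2003N$ vertices as follows.
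\begin{itemize}
\item There are $N$ \emph{variable} vertices, identified with $[N]$.
\item There are $2N$ \emph{reference} vertices $z_{s,i}$, for $s=\pm1$ and $i\in[N]$. Every $z_{1,i}$ is adjacent to every $z_{-1,i'}$.
\item For each $j\in[m]$ and each of the four vectors $s\in\{\pm1\}^{T_j}$ with product $1$, there is a vertex $y_{j,s}$ adjacent to $z_{c_j,i_j}$. It is joined to each $u\in T_j$ by an edge if $s_u=1$, and by a new path of length two if $s_u=-1$.
\end{itemize}
In the far distribution, $c$ is uniform. In the close distribution, $c_j=-\prod_{u\in T_j}x^*_u$ for a uniform $x^*\in\{\pm1\}^N$.

\medskip\noindent\emph{The distances differ.} Name the sides $\pm1$. Call a bipartition \emph{canonical} if each $z_{s,i}$ is on side $s$, and let $x_u$ be the side of variable $u$. In a canonical bipartition, the least number of monochromatic edges on the edges and paths at $y_{j,s}$ is the minority count among the four signs $c_j$ and $(s_ux_u)_{u\in T_j}$.

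If $\prod_{u\in T_j}x_u=-c_j$, each of the four minority counts is $1$, for a total of $4$. Otherwise they are $0,2,2,2$, for a total of $6$. So $b(B)\le4m$ in the close distribution.

In the far distribution, two events hold with probability $1-o(1)$ as $N\to\infty$. First, every $x$ violates at least $0.45m$ of the equations $\prod_{u\in T_j}x_u=-c_j$, since Hoeffding's inequality bounds the failure probability by $2^Ne^{-m/200}$. Second, by Chebyshev's inequality, no index occurs more than $N/8$ times among the $i_j$.

Take any bipartition. After swapping the sides if necessary, some number $r\le N$ of reference vertices are not on their canonical side. They cause at least $Nr-r^2/2\ge Nr/2$ monochromatic edges among the reference vertices. Moving them back removes these edges and creates at most $4r\cdot N/8$ others. So some optimal bipartition is canonical, and $b(B)\ge4.9m$.

Let $G$ be the $\ell$-fold blow-up of $B$ for $\ell:=\lfloor n\sqrt{\eps/(8m)}\rfloor$, padded with isolated vertices. Our choice of $N$ ensures $2003N\ell\le n$. In the close case, $\dbip(G)\le8m\ell^2\le\eps n^2$. In the far case, $\dbip(G)\ge9.8m\ell^2\ge\frac65\eps n^2$ for large $n$.

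\medskip\noindent\emph{The distributions are hard to distinguish.} A query to $G$ is answered by at most one query to $B$, and only the pairs $\{y_{j,s},z_{s',i}\}$ have random answers. View such a query as a guess that $i_j=i$. A wrong guess is answered ``no'' whatever $c_j$ is. After a correct guess, we reveal $c_j$ and $i_j$ for free.

In both distributions, any $\gamma N$ or fewer coordinates of $c$ are independent and uniform, and $c$ is independent of the $i_j$. So the two transcripts can be coupled to agree unless more than $\gamma N$ coordinates are revealed.

Consider an algorithm with $Q$ queries, run on the far distribution. Each of the first $N/2$ guesses for a given $j$ succeeds with conditional probability at most $2/N$. At most $2Q/N$ values of $j$ receive more than $N/2$ guesses. Thus at most $4Q/N$ coordinates are revealed in expectation. If $Q\le\gamma N^2/40$, the distinguishing advantage is at most $\frac1{10}$. Hence $Q=\Omega(\eps^{-2})$, which proves part (ii).

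\section{Conclusion}\label{sec:conclusion}

Up to logarithmic factors, testing bipartiteness takes $\eps^{-3/2}$ queries, and tolerant testing with any fixed ratio in $(1,\frac65]$ takes $\eps^{-2}$. Three questions remain. For larger constant ratios, including the ratio $2+\Omega(1)$ of~\cite{GMRS22}, the non-adaptive exponent is $2$ by Theorem~\ref{theo:main} and~\cite{BT04}, but the adaptive exponent is only known to lie in $[\frac32,2]$. We also do not know whether adaptivity can improve the factor $k^{-4}$. Finally, removing the logarithm from Lemma~\ref{lem:offset} would make Theorem~\ref{theo:main} match Theorem~\ref{theo:lower}(i) up to constant factors.

\appendix
\section{Remaining Proofs of Sections~\ref{sec:correct} and~\ref{sec:lower}}\label{sec:app}

The first lemma is a form of the contraction inequality~\cite{LT91,M16}.

\begin{lem}\label{lem:contraction}
Let $\Phi$, $\psi_v$ and $F_{v,i}$ be finitely many bounded functions on a set. Suppose that $|\psi_v(\xi)-\psi_v(\xi')|\le\max_i|F_{v,i}(\xi)-F_{v,i}(\xi')|$ for all $v,\xi,\xi'$. Then
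\[
\E\sup_\xi\Big(\Phi+\sum_v\sigma_v\psi_v\Big)\le\E\sup_\xi\Big(\Phi+\sum_{v,i}\sigma_{v,i}F_{v,i}\Big).
\]
\end{lem}

\begin{proof}
We replace one $v$ at a time, conditioning on all other signs and absorbing their terms into $\Phi$. Put $Z(\xi):=\sum_i\sigma_{v,i}F_{v,i}(\xi)$. By Jensen's inequality, $\E|Z(\xi)-Z(\xi')|\ge\max_i|F_{v,i}(\xi)-F_{v,i}(\xi')|$. Hence
\begin{align*}
\E\sup_\xi(\Phi+\sigma_v\psi_v)&=\tfrac12\sup_{\xi,\xi'}\big(\Phi(\xi)+\Phi(\xi')+\psi_v(\xi)-\psi_v(\xi')\big)\\
&\le\tfrac12\,\E\sup_{\xi,\xi'}\big(\Phi(\xi)+\Phi(\xi')+|Z(\xi)-Z(\xi')|\big).
\end{align*}
Swapping $\xi$ and $\xi'$ shows that the absolute value may be dropped. The right side is then $\frac12\E\sup(\Phi+Z)+\frac12\E\sup(\Phi-Z)=\E\sup(\Phi+Z)$.
\end{proof}

The second lemma is the usual expansion property of random sparse systems, as in~\cite{BOT02}.

\begin{lem}\label{lem:triples}
There is $\gamma>0$ such that, for all large $N$, there are $200N$ three-element subsets of $[N]$ of which any $\gamma N$ or fewer have linearly independent incidence vectors over $\mathbb F_2$.
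\end{lem}

\begin{proof}
Choose the triples independently and uniformly. If $r$ of them sum to zero, they lie in a set of $\lfloor3r/2\rfloor$ points. For $r\le N/2$, this happens with probability at most
\[
\binom{200N}r\binom N{\lfloor3r/2\rfloor}\Big(\frac{3r}{2N}\Big)^{3r}\le\Big(C\sqrt{r/N}\Big)^r
\]
for an absolute constant $C\ge1$. With $\gamma=1/(4C^2)$, the sum of these bounds over $1\le r\le\gamma N$ tends to $0$ as $N\to\infty$.
\end{proof}

\end{document}
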